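\documentclass{article}

\usepackage{a4wide}
\usepackage{times}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{tikz}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}

\newcommand{\Maj}{\textsc{Maj}}
\newcommand{\mBWBP}{\textup{mBWBP}}
\newcommand{\mNC}{\textup{mNC}^1}
\newcommand{\AC}{\textup{AC}^0}
\newcommand{\rk}{\mathsf{rk}}
\newcommand{\sens}{\mathsf{sens}}
\newcommand{\as}{\mathsf{as}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\q}{{\boldsymbol q}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\A}{\mathcal{A}}

\begin{document}

\title{On the Length of Monotone Branching Programs of Bounded Width}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the conjecture of Grigni and Sipser that majority has no monotone branching programs of constant width and polynomial length. Thus, Barrington's theorem fails for monotone computation. For every fixed $w \ge 2$, programs of width $w$ for the majority of $n$ bits must be of length $2^{\Omega(n^{1/(w-1)})}$, which is optimal up to a factor of $\log n$ in the exponent. Polynomial length requires width $(1-o(1))\log n/\log\log n$, and the constant widths form a strict hierarchy. The proof bounds the sensitivity of a program by cutting its runs into pieces that resemble the tree witnesses of query rewriting. We also obtain lower bounds for hypergraph programs and nonrecursive datalog rewritings, and show that min-plus formulas cannot be simulated efficiently by algebraic branching programs of constant width.
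\end{abstract}


\section{Introduction}\label{intro}

This paper is about monotone computation with a constant amount of memory. A \emph{nondeterministic branching program} (NBP) of \emph{width} $w$ and \emph{length} $L$ is a directed graph whose nodes are arranged in nonempty layers $V_0,\dots,V_L$ of at most $w$ nodes each. The layers $V_0$ and $V_L$ consist of the source and the sink, respectively. Every arc leads from one layer to the next and is labelled with $0$, $1$, a variable $x_i$ or its negation. The program accepts an input if some path from the source to the sink has all its labels true. It is \emph{monotone} if no label is a negated variable.

By Barrington's theorem~\cite{Barrington89}, every polynomial-size Boolean formula can be converted to a branching program of width 5 and polynomial length. The best-known consequence is that constant memory suffices for the \emph{majority} function
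\begin{equation*}
\Maj_n(x_1,\dots,x_n) = 1 \qquad\text{iff}\qquad x_1 + \dots + x_n > n/2.
\end{equation*}
Majority also has \emph{monotone} formulas of polynomial size and logarithmic depth~\cite{Valiant84}, but Barrington's construction introduces negations even if the given formula has none. Can they be avoided? In other words, does the class $\mBWBP$ of functions with monotone NBPs of constant width and polynomial length coincide with the class $\mNC$ of functions with polynomial-size monotone formulas? Grigni and Sipser~\cite{GrigniSipser92} raised this problem in 1992 and conjectured that majority is not in $\mBWBP$. The conjecture is quoted as open in the recent work of Komarath, Mittal and Sarma~\cite{KMS26}. Since $\mBWBP \subseteq \mNC$, lower bounds for monotone formulas carry over to programs of constant width, but they cannot separate the two classes. For majority, the best bounds we know of are Markov's $\Omega(n^2)$ for the number of arcs in monotone NBPs of any width~\cite{Markov62,Jukna12}, and $\Omega(n\log n)$ for the length of constant-width programs with negations~\cite{AlonMaass88,BPRS90}.

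We prove the conjecture and determine, almost exactly, how length is traded for width. Our results are as follows, where $w \ge 2$ is fixed:
\begin{enumerate}\itemsep=0pt
\item[(\emph{i})] the shortest monotone NBP of width $w$ for $\Maj_n$ has length between $2^{\Omega(n^{1/(w-1)})}$ and $2^{O(n^{1/(w-1)}\log n)}$, and so $\mBWBP \ne \mNC$;

\item[(\emph{ii})] monotone NBPs of polynomial length for $\Maj_n$ have width at least $(1-o(1))\log n/\log\log n$;

\item[(\emph{iii})] monotone NBPs of polynomial length and width $w+1$ compute more functions than those of width $w$;

\item[(\emph{iv})] a monotone NBP of width $w$ and length $L\ge 2$ has average sensitivity $O(\log^{w-1} L)$ and, for odd $n$, agrees with $\Maj_n$ on at most a fraction $1/2 + O(n^{-1/2}\log^{w-1} L)$ of the inputs;

\item[(\emph{v})] over the min-plus semirings, some polynomial-size formulas require algebraic branching programs of length $2^{n^{\Omega(1)}}$ in every constant width, which answers a question of~\cite{KMS26}.
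\end{enumerate}
Results (\emph{i})--(\emph{iv}) also hold for monotone circuits of width $w$.

Our proof has a parallel in the analysis of query rewritings by Kikot, Kontchakov, Podolskii and Zakharyaschev~\cite{KKPZ14}. They cut a homomorphism from a query to a canonical model at the points where it touches the data. Each of the pieces that leave the data, called a \emph{tree witness}, can be checked knowing only the individual at its root. The size of a rewriting is then governed by the way in which the witnesses overlap, and it is small if they are \emph{compatible}, that is, nested or disjoint. Our decomposition of the runs of a program is similar. We confine the number of reachable nodes to an interval, or \emph{band}, and cut a run at the moments when this number touches one end of the band. Every piece depends only on the input and the state at its root, and it lives in a smaller band. Monotonicity makes the pieces for two comparable inputs compatible, so that the effect of flipping a bit can be traced to a single piece. A counting argument then shows that enlarging the band by one costs only a logarithmic factor in sensitivity. This part of the paper is self-contained. The theorems of~\cite{KKPZ14} are used in Section~\ref{sec:appl}, where we carry our lower bound over to hypergraph programs and rewritings.

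The closest earlier results concern three other models. First, monotone formulas of depth $w$ can be evaluated by monotone circuits of width $w$. For such formulas, the lower bound in (\emph{i}) and the sensitivity bound in (\emph{iv}) are due to Boppana~\cite{Boppana86,Boppana97}; see also~\cite{Hastad86}. Our upper bound comes from the known formulas of depth $w$~\cite{KPPY84}. Second, Doron, Meka, Reingold, Tal and Vadhan~\cite{DMRTV21} showed that constant-width programs whose transitions preserve a \emph{linear} order on the states have the same power as $\AC$. The states of a monotone NBP are only partially ordered, and $\mBWBP$ is not contained in $\AC$ (Example~\ref{ex:parity}). Third, width hierarchies are known for monotone \emph{arithmetic} circuits~\cite{AJS09} and branching programs~\cite{DR26}. In the latter paper, D\"orfler and Rogovskyy also separate constant width from monotone arithmetic formulas, by decomposing a program into narrower ones. These arguments count the monomials of the computed polynomial, and so do not apply to Boolean programs, which can exploit the laws $x \land x = x$ and $x \lor (x\land y) = x$.


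\section{Ordered Programs}\label{sec:ordered}

An \emph{input} is a vector $\alpha \in \{0,1\}^n$. Inputs are ordered componentwise, and two inputs are \emph{neighbours} if they differ in exactly one position. In particular, neighbours are comparable. For any function $F$ on inputs, the \emph{sensitivity} $\sens_F(\alpha)$ is the number of neighbours $\beta$ of $\alpha$ with $F(\beta) \ne F(\alpha)$. Expectations are taken over the uniform distribution on inputs. We write $\as(F) = \E[\sens_F]$ for the \emph{average sensitivity} of $F$, and $\|g\|_p = \E[g^p]^{1/p}$ for a nonnegative function $g$. Logarithms are to base 2.

We assume that layered NBPs have no parallel arcs. This does not affect the class $\mBWBP$. Indeed, a step with $k$ arcs between $V_{t-1}$ and $V_t$ can be replaced by $k+2$ steps that carry along copies of both layers and insert the arcs one at a time, which at most doubles the width.

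A \emph{monotone circuit of width $w$ and length $L$} has $L$ nonempty layers of at most $w$ gates each, the last of which consists of the output gate. Every gate is the $\land$ or $\lor$ of two arguments, which can be constants, variables or gates of the previous layer.

It will be convenient to treat both models at once. An \emph{ordered program} consists of pairwise disjoint finite partially ordered sets $Q_0,\dots,Q_L$ of \emph{states}, $L \ge 1$, and maps $\delta_t \colon Q_{t-1} \times \{0,1\}^n \to Q_t$, for $1 \le t \le L$, such that
\begin{itemize}\itemsep=0pt
\item[--] each $Q_t$ has a least element $\bot_t$ and a greatest element $\top_t \ne \bot_t$, and $Q_L = \{\bot_L,\top_L\}$;
\item[--] if $q \le q'$ and $\alpha \le \beta$ then $\delta_t(q,\alpha) \le \delta_t(q',\beta)$.
\end{itemize}
The \emph{run from $q \in Q_s$ on $\alpha$} is the sequence $q^\alpha_s,\dots,q^\alpha_L$ with $q^\alpha_s = q$ and $q^\alpha_t = \delta_t(q^\alpha_{t-1},\alpha)$. By induction on $t$, the state $q^\alpha_t$ is monotone in both $q$ and $\alpha$. A run \emph{accepts} if it ends in $\top_L$ and \emph{rejects} otherwise. The program \emph{computes} the Boolean function $f$ such that $f(\alpha) = 1$ iff the run from $\bot_0$ on $\alpha$ accepts.

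The \emph{size} of an ordered program is its total number of states. The program is \emph{of height $h$} if no $Q_t$ contains a chain of more than $h+1$ elements. It is \emph{of fan-in $r$} if, for all $t$ and $q$, the map $\delta_t(q,\cdot)$ depends on at most $r$ variables.

\begin{lemma}\label{lem:models}
Let $w \ge 2$. If $f$ is computed by a monotone NBP or circuit of width $w$ and length $L$, then it is computed by an ordered program of height $w$, fan-in $w^2$ and size at most $2^w(L+1)$.
\end{lemma}
\begin{proof}
For an NBP, let $Q_t$ be the set of subsets of $V_t$ ordered by inclusion. Let $\delta_t(X,\alpha)$ be the set of nodes entered from $X$ by an arc whose label is true under $\alpha$; for $t=1$, we use $V_0$ in place of $X$. There are at most $w^2$ arcs between two layers, which gives the bound on the fan-in.

For a circuit, let $Q_t$, for $t \ge 1$, be the set of assignments of truth-values to the gates of layer $t$, ordered componentwise, and let $\delta_t$ evaluate these gates. This involves at most $2w \le w^2$ variables. For $Q_0$ we take a two-element chain, which is ignored by $\delta_1$.
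\end{proof}

\begin{example}\label{ex:parity}\em
Consider the monotone NBP in which every inner layer has two nodes, $0$ and $1$, the source is a node $0$ and the sink is a node $1$. In step $t$, the arc from $i$ to $j$ is labelled with a variable $y_t$ if $i=j$, and with a variable $x_t$ otherwise. The states for an inner layer are $\emptyset$, $\{0,1\}$ and the two incomparable singletons. On the inputs with $y_t = \neg x_t$ for all $t$, the run moves between the singletons and computes the parity of $x_1,\dots,x_L$. So the function computed by this program is not in $\AC$~\cite{Hastad86}. On a random input, however, the run is unlikely to stay among the singletons for long, because it leaves them as soon as $x_t = y_t$.
\end{example}

In the next section, we study how runs leave such intermediate regions of states in general.


\section{Exit Witnesses}\label{sec:witnesses}

Fix an ordered program of height $h$, size $S$ and fan-in $r$ that computes a function $f$. We define the \emph{rank} of a state $q \in Q_t$ by taking $\rk(\top_t) = h$ and, for $q \ne \top_t$, letting $\rk(q)$ be the largest $k$ for which there is a chain $\bot_t = c_0 < \dots < c_k = q$. The states of rank $0$ are precisely the $\bot_t$, the states of rank $h$ are precisely the $\top_t$, and
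\begin{equation}\label{eq:rank}
q < q' \quad\text{implies}\quad \rk(q) < \rk(q').
\end{equation}

A \emph{band} is a pair $B = [a,b]$ of integers with $1 \le a \le b+1 \le h$. It \emph{contains} the ranks $k$ with $a \le k \le b$, and its \emph{size} is $b-a+1$. Note that there are $h$ different bands of size $0$, and at most $h$ bands of any other size.

Take a band $B = [a,b]$, a state $q \in Q_s$ with $s < L$, and an input $\alpha$. The rank of $q$ itself can be arbitrary. The \emph{exit time} of the run from $q$ on $\alpha$ is the least $\tau > s$ such that $B$ does not contain $\rk(q^\alpha_\tau)$. It exists because the states in $Q_L$ have ranks $0$ and $h$. Exactly one of the following two cases holds.
\begin{itemize}
\item[--] If $\rk(q^\alpha_\tau) > b$, we say that the run exits \emph{upwards}. We then let $\sigma$ be the largest $t$ with $s < t < \tau$ and $\rk(q^\alpha_t) = a$, or $\sigma = s$ if there is no such $t$.
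\item[--] If $\rk(q^\alpha_\tau) < a$, we say that the run exits \emph{downwards}. We then let $\sigma$ be the largest $t$ with $s < t < \tau$ and $\rk(q^\alpha_t) = b$, or $\sigma = s$ if there is no such $t$.
\end{itemize}
We call the segment $q^\alpha_\sigma,\dots,q^\alpha_\tau$ the \emph{exit witness} of $\alpha$, the state $q^\alpha_\sigma$ its \emph{root}, and $\sigma$ its \emph{root time}. If $B$ has positive size, then the \emph{inner band} of the witness is $[a+1,b]$ in the first case and $[a,b-1]$ in the second. By the choice of $\sigma$, the run from the root on $\alpha$ exits the inner band at the same time $\tau$ and in the same direction.

The \emph{exit function} $F_{q,B} \colon \{0,1\}^n \to \mathbb{Z}$ records the direction and the two ends of the witness:
\begin{equation*}
F_{q,B}(\alpha) \ = \ \pm\bigl((L-\tau)\cdot L + (L-\sigma)\bigr),
\end{equation*}
where the sign is $+$ for an upward exit and $-$ for a downward one. Since $1 \le L - \sigma \le L$, this value is nonzero and determines the direction, $\tau$ and $\sigma$. Its absolute value decreases strictly as the pair $(\tau,\sigma)$ increases lexicographically.

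\begin{example}\label{ex:runs}\em
Figure~\ref{fig:runs} shows the ranks of two runs from the same state of $Q_0$ on inputs $\alpha \le \beta$. Both exit the band $[1,3]$ upwards at time $7$. The root time is $2$ for $\beta$ and $5$ for $\alpha$, so one witness is nested in the other. At time $2$, the run on $\alpha$ is trapped between the lower end of the band and the run on $\beta$, and so the two runs are in the same state by~\eqref{eq:rank}. From this state, they exit the smaller band $[2,3]$ differently: the run on $\beta$ upwards at time $7$, and the run on $\alpha$ downwards at time $5$.
\end{example}

\begin{figure}[ht]
\centerline{%
\begin{tikzpicture}[xscale=1.1,yscale=0.65,
root/.style={circle,draw=black,thick,minimum size=2mm,inner sep=0pt}]\small
\fill[gray!15] (0.6,0.7) rectangle (7.4,3.3);
\foreach \y in {1,...,4} {\node at (0.2,\y) {$\y$};}
\foreach \x in {1,...,7} {\node at (\x,0.2) {$\x$};}
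\node at (-0.5,4) {rank};
\node at (7.8,0.2) {time};
\draw[thick] (1,2) -- (2,1) -- (3,2) -- (4,3) -- (5,2) -- (6,3) -- (7,4);
\draw[thick,dashed] (1,1) -- (2,1) -- (3,2) -- (4,2) -- (5,1) -- (6,2) -- (7,4);
\node[root,fill=black] at (2,1) {};
\node[root,fill=white] at (5,1) {};
\node at (3.2,2.75) {$\beta$};
\node at (6.1,1.5) {$\alpha$};
\end{tikzpicture}}%
\caption{The runs from Example~\ref{ex:runs} and the roots of their exit witnesses.}\label{fig:runs}
\end{figure}

The next two lemmas show that this situation is typical. Their proofs use no property of ranks except~\eqref{eq:rank}. So the two directions of exit are symmetric: they are interchanged by reversing the orders on states and inputs and replacing each rank $k$ with $h-k$.

\begin{lemma}\label{lem:monotone}
If $\alpha \le \beta$ then $F_{q,B}(\alpha) \le F_{q,B}(\beta)$.
\end{lemma}
\begin{proof}
Suppose the run on $\alpha$ exits upwards at time $\tau$. As $q^\alpha_t \le q^\beta_t$ for all $t$, we have $\rk(q^\beta_t) \ge a$ for $s < t < \tau$, and $\rk(q^\beta_\tau) > b$. So the run on $\beta$ exits upwards at some time $\tau' \le \tau$. If $\tau' < \tau$, we are done. If $\tau' = \tau$ then, for $s<t<\tau$, the equality $\rk(q^\beta_t) = a$ implies $\rk(q^\alpha_t) = a$. Hence the root time for $\beta$ does not exceed that for $\alpha$, and the claim follows again.

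The case where the run on $\beta$ exits downwards is symmetric. In the only remaining case, we have $F_{q,B}(\alpha) < 0 < F_{q,B}(\beta)$.
\end{proof}

\begin{lemma}\label{lem:local}
Let $B$ be a band of positive size and $F = F_{q,B}$. Suppose $\alpha$ and $\beta$ are comparable inputs with $F(\alpha) \ne F(\beta)$ and $|F(\alpha)| \le |F(\beta)|$. Let $q'$ be the root and $B'$ the inner band of the exit witness of $\beta$. Then the run from $q$ on $\alpha$ passes through $q'$, and $F_{q',B'}(\alpha) \ne F_{q',B'}(\beta)$.
\end{lemma}
\begin{proof}
By symmetry, we can assume that the run on $\beta$ exits $B = [a,b]$ upwards. Let $\tau$ be its exit time and $\sigma$ its root time. We have $F(\alpha) < F(\beta)$, and so $\alpha \le \beta$ by Lemma~\ref{lem:monotone}. Since $|F(\alpha)| \le |F(\beta)|$, the run on $\alpha$ does not exit $B$ before time $\tau$.

If $\sigma = s$ then $q^\alpha_\sigma = q = q'$. Otherwise, $s < \sigma < \tau$, whence $\rk(q^\alpha_\sigma) \ge a = \rk(q')$. We also have $q^\alpha_\sigma \le q^\beta_\sigma = q'$, and so $q^\alpha_\sigma = q'$ by~\eqref{eq:rank}. This proves the first claim.

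The run from $q'$ on $\beta$ exits $B' = [a+1,b]$ upwards at time $\tau$. Suppose $F_{q',B'}(\alpha) = F_{q',B'}(\beta)$. Then the same is true of the run from $q'$ on $\alpha$. By the first claim, this means that $a < \rk(q^\alpha_t) \le b$ for $\sigma < t < \tau$, and $\rk(q^\alpha_\tau) > b$. Thus, the run from $q$ on $\alpha$ exits $B$ upwards at time $\tau$, with root time $\sigma$. But then $F(\alpha) = F(\beta)$, contrary to our assumption.
\end{proof}

For $0 \le m \le h-1$, we set
\begin{equation*}
\kappa_m(\alpha) \ = \ \max\bigl\{\, \sens_{F_{q,B}}(\alpha) \mid q \in Q_0 \cup \dots \cup Q_{L-1} \text{ and } B \text{ is a band of size } m \,\bigr\}.
\end{equation*}
Given a function $\kappa \colon \{0,1\}^n \to \mathbb{N}$, we say that $F \colon \{0,1\}^n \to \mathbb{Z}$ is \emph{$\kappa$-tame} if it is monotone and, for every input $\alpha$,
\begin{enumerate}\itemsep=0pt
\item[(T1)] at most $\kappa(\alpha)$ neighbours $\beta$ of $\alpha$ satisfy $F(\beta) \ne F(\alpha)$ and $|F(\beta)| \le |F(\alpha)|$;
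\item[(T2)] for each integer $v$ with $|v| > |F(\alpha)|$, at most $\kappa(\alpha)$ neighbours $\beta$ of $\alpha$ satisfy $F(\beta) = v$.
\end{enumerate}

\begin{lemma}\label{lem:tame}
If $B$ is a band of size $m \ge 1$, then $F_{q,B}$ is $\kappa_{m-1}$-tame.
\end{lemma}
\begin{proof}
Monotonicity is Lemma~\ref{lem:monotone}. For (T1), let $q'$ and $B'$ be the root and the inner band of the exit witness of $\alpha$. By Lemma~\ref{lem:local}, with the roles of $\alpha$ and $\beta$ exchanged, every neighbour $\beta$ counted in (T1) satisfies $F_{q',B'}(\beta) \ne F_{q',B'}(\alpha)$. As $B'$ is of size $m-1$, there are at most $\kappa_{m-1}(\alpha)$ such neighbours.

For (T2), consider the neighbours $\beta$ of $\alpha$ with $F_{q,B}(\beta) = v$. Their exit witnesses have the same direction, hence the same inner band $B'$, and the same root time $\sigma$. By the first claim of Lemma~\ref{lem:local}, they also have the same root, namely $q' = q^\alpha_\sigma$. By the second claim, all these $\beta$ satisfy $F_{q',B'}(\beta) \ne F_{q',B'}(\alpha)$, and so again there are at most $\kappa_{m-1}(\alpha)$ of them.
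\end{proof}

It remains to relate the exit functions to $f$. We do this by running the program from its two extreme states, starting further and further back in time, as in coupling from the past~\cite{ProppWilson96}; cf.~also~\cite{DMRTV21}. Denote by $\partial f$ the function that equals $1$ on the inputs $\alpha$ with $\sens_f(\alpha) > 0$, and $0$ on the others.

\begin{lemma}\label{lem:top}
$\as(f) \le 2\,\E[\kappa_{h-1} \cdot \partial f]$.
\end{lemma}
\begin{proof}
Let $B = [1,h-1]$. A run exits $B$ upwards by reaching some $\top_\tau$, and downwards by reaching some $\bot_\tau$. Call a time $t < L$ \emph{positive} for $\alpha$ if $F_{\bot_t,B}(\alpha) > 0$, and \emph{negative} for $\alpha$ if $F_{\top_t,B}(\alpha) < 0$. Let $d(\alpha)$ be the largest time that is positive or negative for $\alpha$, or $-1$ if there is none.

We claim that, for $d(\alpha) < t \le L$, the run from $\bot_t$ on $\alpha$ rejects and the run from $\top_t$ on $\alpha$ accepts. This is clear for $t = L$. If $d(\alpha) < t < L$ then $t$ is neither positive nor negative. So the run from $\bot_t$ reaches a later least state and the run from $\top_t$ a later greatest state, and the claim follows by downward induction.

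In particular, $f(\alpha) = 0$ if $d(\alpha) = -1$. Suppose $t = d(\alpha) \ge 0$. If $t$ is positive, then the run from $\bot_t$ reaches some $\top_\tau$ with $\tau > t$, and so accepts by the claim. By monotonicity, the run from every state of $Q_t$ accepts, whence $f(\alpha) = 1$. Likewise, if $t$ is negative then $f(\alpha) = 0$.

Now consider a pair $\{\alpha,\beta\}$ of neighbours with $f(\alpha) \ne f(\beta)$. Name them so that $d(\alpha) \ge d(\beta)$, and charge the pair to $\alpha$. We have $t = d(\alpha) \ge 0$, for otherwise $f(\alpha) = f(\beta) = 0$. If $t$ is positive for $\alpha$, then it is not positive for $\beta$, since this would give $d(\beta) = t$ and $f(\beta) = 1 = f(\alpha)$. Thus, $F_{\bot_t,B}$ takes different values on $\alpha$ and $\beta$. If $t$ is negative for $\alpha$, the same holds for $F_{\top_t,B}$. In either case, the exit function in question is determined by $\alpha$ alone. So at most $\kappa_{h-1}(\alpha)$ pairs are charged to $\alpha$, and none if $\partial f(\alpha) = 0$. The lemma follows because the total number of pairs is $2^{n-1}\as(f)$.
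\end{proof}


\section{Sensitivity of Ordered Programs}\label{sec:sens}

The sensitivity of a $\kappa$-tame function can be much larger than $\kappa$ on individual inputs, as (T2) does not limit the number of values $v$. We show now that such inputs are rare. The reason is that many neighbours of such an input are almost as sensitive, while (T1) prevents these neighbours from being counted too often. We express this in terms of moments of sensitivity, which were studied for DNFs and $\AC$ in~\cite{GSTW16}. The use of H\"older's inequality below follows the standard proof of Doob's maximal inequality.

\begin{lemma}\label{lem:moment}
If $F$ is $\kappa$-tame then $\|\sens_F\|_p \le 5p\,\|\kappa\|_p$, for every integer $p \ge 2$.
\end{lemma}
\begin{proof}
Let $U(\alpha)$ be the set of neighbours $\beta$ of $\alpha$ with $F(\beta) > |F(\alpha)|$, and let $u(\alpha) = |U(\alpha)|$. Let $u'(\alpha)$ be the number of neighbours $\beta$ with $F(\beta) < -|F(\alpha)|$. By (T1),
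\begin{equation}\label{eq:split}
\sens_F \ \le \ \kappa + u + u'.
\end{equation}

Fix $\alpha$, put $k = \kappa(\alpha)$ and $l = u(\alpha)$, and list the elements of $U(\alpha)$ as $\beta_1,\dots,\beta_l$ in such a way that $F(\beta_1) \ge \dots \ge F(\beta_l) > 0$. Since $F$ is monotone, each $\beta_j$ is obtained from $\alpha$ by changing a $0$ to $1$. We claim that
\begin{equation}\label{eq:inherit}
u(\beta_j) \ \ge \ j - k, \qquad\text{for } 1 \le j \le l.
\end{equation}
Indeed, by (T2), at least $j-k$ of the indices $i \le j$ satisfy $F(\beta_i) > F(\beta_j)$. For these $i$, the componentwise disjunctions $\beta_i \lor \beta_j$ are distinct neighbours of $\beta_j$. They all belong to $U(\beta_j)$ because
\begin{equation*}
F(\beta_i \lor \beta_j) \ \ge \ F(\beta_i) \ > \ F(\beta_j) \ = \ |F(\beta_j)|.
\end{equation*}

Now we use the inequality $l^p \le p\sum_{j=1}^{l} j^{p-1}$. The terms with $j > l-k$ contribute at most $k\,l^{p-1}$ to this sum. For $j \le l-k$, we have $j \le u(\beta_{j+k})$ by~\eqref{eq:inherit}. Therefore,
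\begin{equation*}
u(\alpha)^p \ \le \ p\,\kappa(\alpha)\,u(\alpha)^{p-1} \ + \ p \sum_{\beta \in U(\alpha)} u(\beta)^{p-1}.
\end{equation*}
If $\beta \in U(\alpha)$ then $|F(\alpha)| < |F(\beta)|$. So, by (T1) applied at $\beta$, any given $\beta$ belongs to $U(\alpha)$ for at most $\kappa(\beta)$ inputs $\alpha$. Averaging over $\alpha$ and using H\"older's inequality, we obtain
\begin{equation*}
\|u\|_p^p \ \le \ 2p\,\E[\kappa\cdot u^{p-1}] \ \le \ 2p\,\|\kappa\|_p\,\|u\|_p^{p-1},
\end{equation*}
whence $\|u\|_p \le 2p\,\|\kappa\|_p$.

The function $\alpha \mapsto -F(\neg\alpha)$ is tame with respect to $\alpha \mapsto \kappa(\neg\alpha)$. Applying the same argument to it gives $\|u'\|_p \le 2p\,\|\kappa\|_p$. By~\eqref{eq:split} and the triangle inequality, $\|\sens_F\|_p \le (4p+1)\,\|\kappa\|_p$.
\end{proof}

\begin{theorem}\label{thm:sens}
Suppose $f$ is computed by an ordered program of height $h$, size $S$ and fan-in $r$, and let $\mu = \E[\partial f]$. Then, for every integer $p \ge \log(hS)$,
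\begin{equation*}
\as(f) \ \le \ 2r\,(10p)^{h-1}\,\mu^{1-1/p}.
\end{equation*}
\end{theorem}
\begin{proof}
Note that $p \ge 2$ since $S \ge 4$. We show by induction on $m$ that $\|\kappa_m\|_p \le r\,(10p)^m$, for $0 \le m \le h-1$.

A run from $q \in Q_s$ exits a band $B$ of size $0$ at time $s+1$, with root time $s$. So $F_{q,B}(\alpha)$ is determined by $\delta_{s+1}(q,\alpha)$, which gives $\kappa_0 \le r$. For $m \ge 1$, the function $\kappa_m$ is a maximum over at most $hS \le 2^p$ pairs $(q,B)$. By Lemmas~\ref{lem:tame} and~\ref{lem:moment},
\begin{equation*}
\|\kappa_m\|_p^p \ \le \ \sum_{(q,B)} \|\sens_{F_{q,B}}\|_p^p \ \le \ 2^p\,\bigl(5p\,\|\kappa_{m-1}\|_p\bigr)^p,
\end{equation*}
which completes the induction. Finally, Lemma~\ref{lem:top} and H\"older's inequality give $\as(f) \le 2\,\|\kappa_{h-1}\|_p\,\mu^{1-1/p}$.
\end{proof}

\begin{corollary}\label{cor:as}
If $f$ is computed by a monotone NBP or circuit of width $w \ge 2$ and length $L$, then
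\begin{equation*}
\as(f) \ \le \ 2w^2\,\bigl(20\log(4^wL)\bigr)^{w-1}.
\end{equation*}
\end{corollary}
\begin{proof}
The ordered program from Lemma~\ref{lem:models} satisfies $hS \le w\,2^w(L+1) \le 4^wL$. Apply Theorem~\ref{thm:sens} with $p = \lceil \log(4^wL) \rceil \le 2\log(4^wL)$ and use $\mu \le 1$.
\end{proof}


\section{Programs of Bounded Width for Majority}\label{sec:majority}

As $\as(\Maj_n) = \Theta(\sqrt{n})$, Corollary~\ref{cor:as} already proves the conjecture of Grigni and Sipser. To obtain the right exponent, we use the factor $\mu^{1-1/p}$ in Theorem~\ref{thm:sens}.

\begin{theorem}\label{thm:lower}
For all $n \ge 1$ and $w \ge 2$, any monotone NBP or circuit of width $w$ computing $\Maj_n$ has length
\begin{equation*}
L \ \ge \ 4^{-w}\bigl(2^{\,n^{1/(w-1)}/640} - n\bigr).
\end{equation*}
\end{theorem}
\begin{proof}
The sensitivity of $\Maj_n$ is nonzero precisely on the inputs with $\lfloor n/2 \rfloor$ or $\lfloor n/2 \rfloor + 1$ ones, and on these it is at least $n/2$. Thus, $\as(\Maj_n) \ge \mu n/2$. Since $\binom{n}{\lfloor n/2\rfloor}$ is the largest of $n+1$ binomial coefficients, we also have $\mu \ge 1/(n+1)$.

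Let $\lambda = \log(4^wL + n)$ and $p = \lceil \lambda \rceil \le 2\lambda$. Then $\mu^{-1/p} \le 2$. Moreover, $p \ge \log(hS)$ for the ordered program from Lemma~\ref{lem:models}. By Theorem~\ref{thm:sens},
\begin{equation*}
n/2 \ \le \ 2w^2\,(10p)^{w-1}\,\mu^{-1/p} \ \le \ 4w^2\,(20\lambda)^{w-1}.
\end{equation*}
As $8w^2 \le 32^{w-1}$ for $w \ge 2$, it follows that $n \le (640\lambda)^{w-1}$, which is equivalent to the required inequality.
\end{proof}

\begin{corollary}\label{cor:separation}
Majority is not in $\mBWBP$, and so $\mBWBP \subsetneq \mNC$. Moreover, monotone NBPs and circuits of polynomial length for $\Maj_n$ have width at least $(1-o(1))\log n/\log\log n$.
\end{corollary}
\begin{proof}
Suppose $L = n^{O(1)}$ and $2 \le w \le \log n$. Then Theorem~\ref{thm:lower} gives $n^{1/(w-1)} = O(\log n)$, that is, $w-1 \ge \log n/(\log\log n + O(1))$. In particular, majority is not in $\mBWBP$. It is in $\mNC$ by~\cite{Valiant84}. The inclusion $\mBWBP \subseteq \mNC$ is standard: the Boolean matrices describing the steps of an NBP can be multiplied along a balanced binary tree.
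\end{proof}

We show next that the exponent $1/(w-1)$ cannot be improved. The formulas used for this purpose are well known; cf.~\cite{KPPY84,Boppana86}. We recall their construction in order to keep track of the width.

\begin{theorem}\label{thm:upper}
For every fixed $w \ge 2$, the function $\Maj_n$ is computed by monotone NBPs and circuits of width $w$ and length $2^{O(n^{1/(w-1)}\log n)}$.
\end{theorem}
\begin{proof}
By a $\Sigma_d$-formula ($\Pi_d$-formula) we mean a monotone formula with $d$ alternating levels of gates of unbounded fan-in and $\lor$ (respectively, $\land$) at the top. Let $k = \lceil n^{1/(w-1)} \rceil$, and write $|\vec{x}|$ for the sum of the variables in $\vec{x}$. We claim that, for $2 \le d \le w$, every threshold function $[\,|\vec{x}| \ge \theta\,]$ of at most $\min(n,k^{d-1})$ variables has both $\Sigma_d$- and $\Pi_d$-formulas of size $2^{O(k\log n)}$.

For $d=2$, take the DNF and the CNF. For $d>2$, we can assume that $1 \le \theta \le n$, as otherwise the function is constant. Split $\vec{x}$ into blocks $\vec{x}_1,\dots,\vec{x}_k$ of at most $k^{d-2}$ variables each. Then
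\begin{equation*}
[\,|\vec{x}| \ge \theta\,] \ \ = \bigvee_{\theta_1+\dots+\theta_k = \theta}\ \bigwedge_{i=1}^k\, [\,|\vec{x}_i| \ge \theta_i\,] \ \ = \bigwedge_{\theta_1+\dots+\theta_k = \theta-1}\ \bigvee_{i=1}^k\, [\,|\vec{x}_i| \ge \theta_i+1\,],
\end{equation*}
where the $\theta_i$ range over nonnegative integers. We substitute $\Pi_{d-1}$-formulas into the first expression and $\Sigma_{d-1}$-formulas into the second, and merge adjacent gates of the same type. The size grows by a factor of $O(k\,(n+1)^k)$, which proves the claim.

Thus, $\Maj_n$ has a $\Pi_w$-formula of the required size. A circuit of width $w$ can evaluate it depth-first, using one gate in each layer to hold the value accumulated so far at each level of the formula.

To obtain an NBP, we implement $\land$ by connecting programs in series, which does not increase the width. For $\lor$, we take two paths with all arcs labelled with $1$, one leaving the source and the other entering the sink. The programs for the disjuncts are placed one after another between these paths, each being entered from the first path and left to the second. This adds 2 to the width. A disjunction of variables needs single arcs only between the two paths, and so has width 2. Hence $\Pi_1$-formulas need width 1, $\Pi_2$-formulas width 2 and, by induction, $\Pi_w$-formulas width $w$. In both constructions, the length is linear in the size of the formula.
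\end{proof}

In the presence of negations, constant widths above 5 add no power to NBPs of polynomial length. Without negations, every additional node per layer does:

\begin{corollary}\label{cor:hierarchy}
For every $w \ge 2$, there is a sequence of Boolean functions that have monotone NBPs and circuits of width $w+1$ and polynomial length, but no such NBPs or circuits of width $w$.
\end{corollary}
\begin{proof}
Take the majority of the first $m = \lfloor(\log n/\log\log n)^w\rfloor$ out of $n$ variables, for sufficiently large $n$. By Theorem~\ref{thm:upper}, length $2^{O(m^{1/w}\log m)} = n^{O(1)}$ suffices in width $w+1$. By Theorem~\ref{thm:lower}, applied after fixing the other variables, width $w$ requires length $2^{\Omega(m^{1/(w-1)})} = n^{\omega(1)}$.
\end{proof}

Short programs of constant width cannot even approximate majority. We derive this from Corollary~\ref{cor:as} by a standard symmetrisation.

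\begin{corollary}\label{cor:average}
Fix $w \ge 2$ and let $n$ be odd. If $f$ is computed by a monotone NBP or circuit of width $w$ and length $L \ge 2$, then $\Pr[f = \Maj_n] \le 1/2 + O(n^{-1/2}\log^{w-1} L)$.
\end{corollary}
\begin{proof}
Let $g_k$ be the fraction of the inputs with $k$ ones on which $f$ equals $1$, and let $\Delta_k = g_k - g_{k-1}$. There are $e_k = k\binom{n}{k}$ pairs of neighbours with $k-1$ and $k$ ones. Since $f$ is monotone, it takes different values on exactly a fraction $\Delta_k \ge 0$ of them. Let $c_k$ be the sum of $2\Maj_n(\alpha)-1$ over all $\alpha$ with at least $k$ ones. As $c_0 = 0$, we have
\begin{equation*}
\as(f) \ = \ 2^{1-n}\sum_{k=1}^n \Delta_k\, e_k \qquad\text{and}\qquad \Pr[f = \Maj_n] - \frac12 \ = \ \E[f\cdot(2\Maj_n-1)] \ = \ 2^{-n}\sum_{k=1}^n \Delta_k\, c_k.
\end{equation*}
By Corollary~\ref{cor:as}, it suffices to show that $c_k = O(e_k/\sqrt{n})$. Both $c_k$ and $e_k$ are invariant under $k \mapsto n+1-k$, so we can assume that $k \ge (n+1)/2$. Then $c_k = \sum_{i \ge 0}\binom{n}{k+i}$. Each ratio $\binom{n}{k+i}/\binom{n}{k}$ is nonincreasing in $k$, whence $c_k/\binom{n}{k} \le 2^{n-1}/\binom{n}{(n+1)/2} = O(\sqrt{n})$. It remains to note that $e_k \ge \frac{n}{2}\binom{n}{k}$.
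\end{proof}


\section{Hypergraph Programs, Rewritings and Min-Plus Programs}\label{sec:appl}

We now transfer Theorem~\ref{thm:lower} to three other formalisms. In a \emph{hypergraph program} (HGP)~\cite{KKPZ14}, the vertices of a hypergraph are labelled with constants, variables or negated variables. The program accepts $\alpha$ if the vertices whose labels are false under $\alpha$ can be covered by pairwise disjoint hyperedges. It is \emph{monotone} if no label is a negated variable. Given an ordering $v_1,\dots,v_N$ of the vertices, call a hyperedge \emph{active at $i$} if it contains some $v_j$ and $v_k$ with $j \le i \le k$. The HGP is \emph{of cutwidth $c$} if, for some ordering, at most $c$ hyperedges are active at each $i$.

\begin{corollary}\label{cor:hgp}
For every fixed $c \ge 1$, monotone HGPs of cutwidth $c$ for $\Maj_n$ have $2^{n^{\Omega(1)}}$ vertices.
\end{corollary}
\begin{proof}
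We construct a monotone NBP of width $2^c$ and length $N+1$. For $1 \le i \le N$, the nodes of layer $i$ are those sets $Y$ of hyperedges active at $i$ in which at most one hyperedge contains $v_i$. The source is the empty set. There is an arc from $X$ in layer $i-1$ to $Y$ in layer $i$ if $X$ and $Y$ agree on the hyperedges that are active at both $i-1$ and $i$. It is labelled with $1$ if $Y$ covers $v_i$, and with the label of $v_i$ otherwise. All nodes of layer $N$ are joined to the sink by arcs labelled with $1$.

Every nonempty hyperedge is active on an interval of positions. So the paths from the source to the sink correspond to the sets of pairwise disjoint nonempty hyperedges, and all labels on a path are true iff its set covers the vertices with false labels. It remains to apply Theorem~\ref{thm:lower}.
\end{proof}

Next, we consider rewritings in the setting of~\cite{KKPZ14}. A \emph{rewriting} of a Boolean conjunctive query (CQ) $\q$ and an ontology $\T$ is a query without constants that holds in a data instance $\A$ iff $\T,\A \models \q$. It may be a positive existential (PE) formula or a nonrecursive datalog (NDL) program. We say that an NDL-program is \emph{of breadth $w$} if its intensional predicates can be arranged in layers of at most $w$ predicates each, in such a way that all intensional predicates in the body of a clause belong to the layer immediately preceding that of its head. Such a program can be evaluated while storing at most $2w$ derived relations at a time. Neither the arity of the predicates nor the number of clauses is restricted.

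\begin{theorem}\label{thm:ndl}
There are Boolean CQs $\q_n$ and ontologies $\T_n$ of depth~$1$, of size polynomial in $n$, that have polynomial-size PE-rewritings but, for every fixed $w \ge 1$, only have NDL-rewritings of breadth $w$ of size $2^{\Omega(n^{1/(2w)})}$.
\end{theorem}
\begin{proof}
Take a polynomial-size monotone formula for the dual of $\Maj_n$ and regard it as a series-parallel monotone NBP $G$ (not necessarily layered). The constructions of~\cite[Theorem~8 and Lemma~7]{KKPZ14} turn $G$ into a polynomial-size monotone HGP $H$ for $\Maj_n$ in which every vertex belongs to exactly two hyperedges. Apart from three auxiliary ones, the hyperedges of $H$ correspond to arcs and nodes of $G$, and two of them intersect only if they correspond to an arc and one of its ends.

By~\cite[Theorems~13 and~14]{KKPZ14}, there are a CQ $\q_n$ and an ontology $\T_n$ of depth 1, both of polynomial size, with the following properties. The variables of $\q_n$ correspond to the hyperedges of $H$, and its atoms are of the form $R_v(z_e,z_{e'})$, where $e$ and $e'$ are the two hyperedges containing a vertex $v$. Furthermore, $H$ accepts $\alpha$ iff $\T_n,\A_\alpha \models \q_n$, where
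\begin{equation*}
\A_\alpha \ = \ \{\,A_e(a) \mid e \text{ is a hyperedge of } H\,\} \ \cup \ \{\,R_v(a,a) \mid \text{the label of } v \text{ is true under } \alpha\,\}.
\end{equation*}

After the removal of three variables, the Gaifman graph of $\q_n$ becomes a subgraph of a subdivision of $G$. Its treewidth is therefore at most $2+3$. Bienvenu et al.~\cite{BKKPZ18} proved that CQs of bounded treewidth and ontologies of depth 1 have polynomial-size PE-rewritings, which gives the first claim.

Let $\Pi$ be an NDL-rewriting of $\q_n$ and $\T_n$ of breadth $w$. As in~\cite{KKPZ14}, we evaluate it over the $\A_\alpha$ by substituting $a$ for all individual variables. Each intensional predicate then becomes a single bit, and every other atom becomes a constant or one of the $x_i$. A monotone circuit can evaluate the resulting program atom by atom, using $w$ gates for the bits of the previous layer, $w$ gates for the bits of the current layer and one gate for the body of the current clause. This circuit computes $\Maj_n$ and has width $2w+1$ and length $O(|\Pi|)$. The second claim now follows from Theorem~\ref{thm:lower}.
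\end{proof}

Finally, an \emph{algebraic branching program} (ABP) over a commutative semiring is a layered graph as in Section~\ref{intro} whose arcs are labelled with affine forms. It computes the sum, over all paths from the source to the sink, of the products of their labels. Over rings, ABPs of width 3 simulate formulas with polynomial overhead~\cite{BenOrCleve92}. Komarath, Mittal and Sarma~\cite{KMS26} asked whether some constant width suffices over the min-plus semirings $(\mathbb{R}\cup\{\infty\},\min,+)$ and $(\mathbb{R}_{\ge 0}\cup\{\infty\},\min,+)$. They pointed out that a positive answer would refute the conjecture of Grigni and Sipser. Combining this connection with Theorem~\ref{thm:lower}, we obtain:

\begin{corollary}\label{cor:minplus}
Over either min-plus semiring, there are polynomial-size formulas $\varphi_n$ in $n$ variables such that, for every fixed $w \ge 1$, any ABP of width $w$ computing the same function as $\varphi_n$ has length $2^{\Omega(n^{1/(2w-1)})}$.
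\end{corollary}
\begin{proof}
Let $\varphi_n$ be obtained from a polynomial-size monotone formula for $\Maj_n$ by replacing $\lor$ with $\min$ and $\land$ with $+$. The map sending $\infty$ to false and every real number to true is a homomorphism onto the Boolean semiring. Applied to the coefficients of an ABP of width $w$ and length $L$ for $\varphi_n$, it gives a program for $\Maj_n$ whose arcs are labelled with constants or disjunctions of variables. We replace the disjunctions with parallel arcs and eliminate these as in Section~\ref{sec:ordered}. The result is a monotone NBP of width $2w$ and length $O(w^2nL)$, to which Theorem~\ref{thm:lower} applies.
\end{proof}


\section{Conclusions}

By cutting runs into exit witnesses, we showed that monotone programs of constant width $w$ obey the same bound on average sensitivity as circuits of depth $w$, although they can compute functions outside $\AC$. This settles the conjecture of Grigni and Sipser, with the optimal exponent $1/(w-1)$ for every width.

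Three quantitative questions are left unanswered. (\emph{i}) What is the least width in which majority has monotone programs of polynomial length? Corollary~\ref{cor:separation} gives $\Omega(\log n/\log\log n)$, while the formulas of~\cite{Valiant84} give $O(\log n)$. (\emph{ii}) Can length $2^{O(n^{1/(w-1)})}$ be achieved for every fixed $w \ge 3$? (\emph{iii}) Is there an exponential gap between widths $w$ and $w+1$? The gap in Corollary~\ref{cor:hierarchy} is only quasipolynomial.


\end{document}
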